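\documentclass[12pt]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,amsmath}
\newcommand{\eps}{\varepsilon}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\im{\operatorname{Im}}
\def\re{\operatorname{Re}}
\def\dimH{\dim_{\mathrm H}}
\def\dimP{\dim_{\mathrm P}}
\def\area{\operatorname{area}}
\newtheorem{la}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]

\title[Growth and dimension for arbitrary entire functions]{Growth and the dimension of escaping sets and Julia sets of arbitrary entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Bergweiler, Karpi\'nska and Stallard estimated the Hausdorff dimension of the Julia set of a function in the Eremenko--Lyubich class in terms of its growth. We show that their estimate holds for the fast escaping set of every transcendental entire function, and for the Julia set whenever there is no multiply connected Fatou component. In particular, these sets have Hausdorff dimension~$2$ if the order is finite. Their packing dimension is~$2$ regardless of the growth. We also show that finite lower order does not suffice for the estimate of the Hausdorff dimension.
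\end{abstract}
\maketitle

\section{Introduction and main results}

For a transcendental entire function $f$ we write $F(f)$ for the \emph{Fatou set}, where the iterates $f^n$ are locally normal, $J(f)=\C\setminus F(f)$ for the \emph{Julia set}, and $I(f)=\{z:f^n(z)\to\infty\}$ for the \emph{escaping set}. Let $M(r)=M(r,f)$ be the maximum modulus and take $r_*$ such that $M(r)>r$ for $r\geq r_*$. The \emph{fast escaping set}
\[
A(f)=\{z:\text{for some }l\geq0,\ |f^{n+l}(z)|\geq M^n(r_*)\text{ for all }n\}
\]
is a subset of $I(f)$ that does not depend on $r_*$; see \cite{BH,RS12}. Hausdorff and packing dimension are denoted by $\dimH$ and $\dimP$. A survey of the size of these sets is given in \cite[\S9]{BR}.

Most of what is known concerns the Eremenko--Lyubich class $\mathcal B$ of functions whose critical and finite asymptotic values form a bounded set. In this class $I(f)\subset J(f)$, by \cite{EL}. Extending McMullen's theorem \cite{McM} on exponential maps, Bara\'nski \cite{Bar} and Schubert \cite{Sch} showed that $\dimH I(f)=2$ if $f\in\mathcal B$ has finite order. Bergweiler, Karpi\'nska and Stallard \cite{BKS} then proved that $\dimH I(f)\geq1+1/q$ if $f\in\mathcal B$, $q\geq1$ and
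\begin{equation}\label{growth}
\limsup_{r\to\infty}\frac{\log\log\log M(r)}{\log\log r}\leq q .
\end{equation}
Their proof needs only a logarithmic tract.

For functions without such a tract, additional hypotheses have been used. Bergweiler and Karpi\'nska \cite{BK} obtained $\dimH(I(f)\cap J(f))=2$ assuming that there are $A,B,C>1$ with
\[
A\log M(r)\leq\log M(Cr)\leq B\log M(r)
\]
for large $r$. Sixsmith \cite{Six} obtained $\dimH A(f)=2$ for a family of functions of genus zero. Our main result is that the upper bound \eqref{growth} alone is enough.

\begin{thm}\label{thm1}
Let $f$ be a transcendental entire function that satisfies \eqref{growth} for some $q\geq1$. Then
\[
\dimH A(f)\geq1+\frac1q .
\]
If $F(f)$ has no multiply connected component, then also
\[
\dimH\bigl(A(f)\cap J(f)\bigr)\geq1+\frac1q .
\]
\end{thm}

Thus \emph{the escaping set of every transcendental entire function of finite order has Hausdorff dimension~$2$}, and so does the Julia set unless there is a multiply connected Fatou component. Such components do not occur if $f$ is bounded on a curve tending to $\infty$, by \cite{Bak}. In particular they do not occur in $\mathcal B$, so Theorem~\ref{thm1} contains \cite[Theorem~1.1]{BKS}.

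As noted in \cite{BKS}, Stallard's examples \cite{Sta00} show that $1+1/q$ cannot be increased. The hypothesis on $F(f)$ cannot be dropped, because Bishop \cite{Bis} constructed functions of order zero with $\dimH J(f)=\dimP J(f)=1$. Moreover, Bergweiler and Cui \cite{BC} recently showed that $I(f)$ can have area zero for every positive order.

Rippon and Stallard \cite{RS05} proved that $\dimP J(f)=2$ for $f\in\mathcal B$. Bergweiler \cite{Ber} proved that $\dimP(I(f)\cap J(f))=2$ if $F(f)$ has no multiply connected component and $\log\log M(r)/\log\log r\to\infty$. Our method removes this growth condition.

\begin{thm}\label{thm2}
Every transcendental entire function $f$ satisfies $\dimP A(f)=2$. If $F(f)$ has no multiply connected component, then $\dimP(A(f)\cap J(f))=2$.
\end{thm}

It is natural to ask whether the upper limit in \eqref{growth} can be replaced by a lower limit. This is false even in $\mathcal B$. Recall that the \emph{lower order} of $f$ is $\liminf_{r\to\infty}\log\log M(r)/\log r$.

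\begin{thm}\label{thm3}
For each $\eps>0$ there is a function $f\in\mathcal B$ of finite lower order such that $\dimH I(f)=1$ and $\dimH J(f)\leq1+\eps$.
\end{thm}

Without the condition on the lower order, such examples are due to Stallard \cite{Sta91} and to Rempe and Stallard \cite{ReS}.

Theorems~\ref{thm1} and~\ref{thm2} depend only on the behaviour of $f$ where it is large, and we prove them in the following setting.

\begin{defin}
Let $\Omega\subset\C$ be open and let $f$ be holomorphic in $\Omega$ and continuous in $\overline\Omega$. Suppose that, for some $R>0$, we have $|f|>R$ in $\Omega$ and $|f|=R$ on $\partial\Omega$. Put
\[
M_\Omega(r)=\sup\bigl(\{R\}\cup\{|f(z)|:z\in\Omega,\ |z|=r\}\bigr).
\]
We call $\Omega$ a \emph{tract system} of $f$ if $\log M_\Omega(r)/\log r\to\infty$ as $r\to\infty$. The set of points whose orbits stay in $\Omega$ and tend to $\infty$ is denoted by $I(f,\Omega)$.
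\end{defin}

Every direct tract, and hence every logarithmic tract, is a tract system \cite[Theorem~2.1]{BRS}. So the next result also extends \cite[Theorem~1.2]{BKS}.

\begin{thm}\label{thm4}
Let $\Omega$ be a tract system of $f$. Then there is a compact set $E\subset I(f,\Omega)$ with $\dimP E=2$ and the following properties.
\begin{enumerate}
\item[(a)] There is $r_*$ such that $M_\Omega(r)>r$ for $r\geq r_*$ and $|f^n(z)|\geq M_\Omega^n(r_*)$ for all $z\in E$ and $n\geq0$.
\item[(b)] If $U$ is a neighbourhood of a point $z\in E$ and $n$ is large, then $U$ contains a curve that $f^n$ maps onto $\{w:|w|=|f^n(z)|\}$.
\end{enumerate}
If $M_\Omega$ satisfies \eqref{growth} with $q\geq1$, and if $d<1+1/q$, then $E$ can be chosen so that $\dimH E\geq d$.
\end{thm}

To deduce Theorems~\ref{thm1} and~\ref{thm2}, take $\Omega=\{z:|f(z)|>1\}$. Then $M_\Omega(r)=M(r)$ for large $r$, so $E\subset A(f)$ by (a). If some $z\in E$ lies in $F(f)$, then $F(f)$ contains arbitrarily large circles around $0$ by (b). These circles surround points of $J(f)$, so $F(f)$ has a multiply connected component. This way of reaching the Julia set is taken from \cite{Ber}.

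The set $E$ is a Cantor set of the type introduced by McMullen. As in \cite{BKS}, we work in logarithmic coordinates near points of maximum modulus and estimate a measure on $E$ at all scales. As in \cite{Ber,BK}, we use inverse branches of $\log f$ on domains of fixed size, since branches on half-planes are not available.

Two further ingredients are needed. In Section~2 a length--area argument produces many inverse branches whose targets are well spread out, with no information on zeros or singular values. In Section~3 we apply this on `admissible intervals', where $\log M_\Omega$ grows regularly. A target of fixed size need not meet any admissible interval. We therefore choose the branches at random and show in Section~4 that, with positive probability, the orbit meets only admissible intervals. Theorem~\ref{thm3} is proved in Section~5.

\section{Preliminary lemmas}

We write $B(c,r)$ for the open disk with centre $c$ and radius $r$. Koebe's distortion and one quarter theorems give the following.

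\begin{la}\label{koebe}
If $\Phi$ is univalent in $B(c,20)$, $w\in B(c,5)$ and $0<s\leq1$, then
\[
|\Phi'(w)|\geq\tfrac13|\Phi'(c)|\quad\text{and}\quad
\Phi(B(w,s))\supset B\bigl(\Phi(w),\tfrac1{12}s|\Phi'(c)|\bigr).
\]
\end{la}

We also use the mass distribution principle \cite[Propositions~2.2 and~2.3]{Fal}.

\begin{la}\label{mass}
Let $\mu$ be a finite non-zero Borel measure on a compact set $E\subset\C$. If $\limsup_{r\to0}r^{-t}\mu(B(z,r))<\infty$ for all $z\in E$, then $\dimH E\geq t$. If $\liminf_{r\to0}r^{-t}\mu(B(z,r))<\infty$ for all $z\in E$, then $\dimP E\geq t$.
\end{la}

The next lemma is our substitute for the logarithmic change of variable.

\begin{la}\label{core}
There are absolute constants $\Lambda_0,\rho,C>1$ with the following property. Let $\Lambda\geq\Lambda_0$ and let $v$ be a real-valued continuous subharmonic function in $B(0,4\Lambda)$ with
\[
v(0)=0\quad\text{and}\quad v(z)\leq\max\{\re z,\,3\re z\}.
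\]
Suppose that $v=\log|g|$ in $G=\{z:v(z)>-4\Lambda\}$, where $g$ is holomorphic in $G$. Then there are points $z_1,\dots,z_N$, with $N\geq\Lambda^2/C$, such that:
\begin{enumerate}
\item[(i)] the disks $B(z_i,\rho)$ are pairwise disjoint and lie in $G\cap B(0,2\Lambda)$, and $-\Lambda/2<v(z_i)<0$;
\item[(ii)] each branch $F$ of $\log g$ in $B(z_i,\rho)$ maps some subdomain, on which $1/C\leq|F'|\leq C$, bijectively onto $B(F(z_i),25)$;
\item[(iii)] for each $t\in\R$, at most $C\Lambda$ indices $i$ satisfy $t\leq v(z_i)\leq t+1$.
\end{enumerate}
\end{la}

\begin{proof}
The constants $c_1,C_1,C_2,C_3$ below are absolute and do not depend on $\rho$. We choose $\rho$ in Step~4 and take $\Lambda_0$ large in terms of $\rho$. Integrals are with respect to area unless stated otherwise.

\emph{Step 1.} We show that
\begin{equation}\label{strip}
\int_{B(0,2\Lambda)\cap\{t\leq v\leq t+1\}}|\nabla v|^2\leq C_1\Lambda\quad\text{for }t\geq-3\Lambda .
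\end{equation}
Let $\Theta$ be a smooth convex function on $\R$ with $\Theta=0$ on $(-\infty,-1]$, $\Theta''=1$ on $[0,1]$ and $\Theta'\leq3$. Put $V=\Theta(v-t)$. Since $v$ is harmonic in $G$ and $V$ vanishes near every point outside $G$, the function $V$ is smooth, and $\Delta V=\Theta''(v-t)|\nabla v|^2\geq0$ in $G$. Also $0\leq V\leq48\Lambda$. Take a smooth function $\chi\geq0$ with compact support in $B(0,4\Lambda)$ such that $\chi=1$ on $B(0,2\Lambda)$ and $|\Delta\chi|=O(\Lambda^{-2})$. The left side of \eqref{strip} is at most $\int\chi\,\Delta V=\int V\Delta\chi=O(\Lambda)$, as claimed.

Put $W=\{z\in B(0,2\Lambda):v(z)>-2\Lambda\}$. As $v\leq6\Lambda$ in $W$, summing \eqref{strip} gives
\begin{equation}\label{energy}
\int_W|\nabla v|^2\leq C_2\Lambda^2 .
\end{equation}

\emph{Step 2.} Let $S=\{z\in B(0,\Lambda):-\Lambda/2<v(z)<0\}$. If $\Lambda/2<r<\Lambda$, then $\max_{|z|=r}v(z)\geq0$ and $v(-r)<-\Lambda/2$. So the integral of $|\nabla v|$ over $S\cap\partial B(0,r)$ with respect to arc length is at least $\Lambda/2$. Hence $\int_S|\nabla v|\geq\Lambda^2/4$. The set $S'=\{z\in S:|\nabla v(z)|\geq1/30\}$ therefore satisfies $\int_{S'}|\nabla v|\geq\Lambda^2/8$. By \eqref{energy} and the Cauchy--Schwarz inequality, $\area S'\geq2c_1\Lambda^2$ for some $c_1>0$.

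Now put
\[
D(z)=\int_{W\cap B(z,2\rho)}|\nabla v|^2 .
\]
By Fubini's theorem, $\int_\C D\leq4\pi\rho^2C_2\Lambda^2$. With $C_3=4\pi C_2/c_1$ it follows that
\[
Z=\{z\in S':D(z)\leq C_3\rho^2\}\quad\text{satisfies}\quad\area Z\geq c_1\Lambda^2 .
\]

\emph{Step 3.} Let $z\in Z$. We claim that $B(z,\rho)\subset W$. We may assume that $\Lambda\geq2\rho$, so that $B(z,2\rho)\subset B(0,2\Lambda)$. By the Cauchy--Schwarz inequality there is $r\in(\rho,2\rho)$ with
\[
\int_{W\cap\partial B(z,r)}|\nabla v|\,ds\leq(4\pi C_3)^{1/2}\rho<\tfrac12\Lambda ,
\]
provided $\Lambda_0$ is large. The maximum of $v$ on $\partial B(z,r)$ is at least $v(z)>-\Lambda/2$. Thus $v>-\Lambda$ on the whole circle.

Suppose that $v\leq-2\Lambda$ somewhere in $B(z,r)$. For $-2\Lambda<t<-\Lambda$ the set $\{v=t\}\cap B(z,r)$ is then compact and non-empty. Unless $t$ is one of the countably many critical values of $v$, this set contains a smooth closed curve $\gamma$ on which $g'\neq0$. Along $\gamma$ the modulus of $g$ is constant and its argument is strictly monotone, with $|d\arg g|=|\nabla v|\,ds$. Hence $\int_\gamma|\nabla v|\,ds\geq2\pi$. The coarea formula now gives $D(z)\geq2\pi\Lambda$. This contradicts $D(z)\leq C_3\rho^2$ if $\Lambda_0$ is large, and the claim follows.

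\emph{Step 4.} Let $z\in Z$ and let $F$ be a branch of $\log g$ in $B(z,\rho)$. Then $|F'|=|\nabla v|$, so $|F'(z)|\geq1/30$ and $\int_{B(z,\rho)}|F'|^2\leq C_3\rho^2$. The mean value inequality gives $|F'|\leq2\sqrt{C_3}$ in $B(z,\rho/2)$. By Schwarz's lemma there is $\kappa\in(0,\frac12)$, depending only on $C_3$, such that $|F'-F'(z)|\leq1/60$ in $B(z,\kappa\rho)$. In this disk $F$ is therefore univalent and $|F'|\geq1/60$. By Koebe's theorem its image contains $B(F(z),\kappa\rho/120)$. We choose $\rho=3000/\kappa$.

Let $\{z_1,\dots,z_N\}$ be a maximal subset of $Z$ with mutual distances at least $2\rho$. Then $4\pi\rho^2N\geq c_1\Lambda^2$, and (i) and (ii) hold. If $t\leq v(z_i)\leq t+1$, then the preimage of $B(F(z_i),1)$ given by (ii) lies in $\{t-1\leq v\leq t+2\}$, and the integral of $|\nabla v|^2$ over it equals $\pi$. These preimages are disjoint, so (iii) follows from \eqref{strip}.
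\end{proof}

\section{Admissible intervals}

Let $f$ and $\Omega$ be as in Theorem~\ref{thm4}. After conjugating by $z\mapsto Rz$ we may assume that $R=1$. Define $u(\zeta)=\log|f(e^\zeta)|$ if $e^\zeta\in\Omega$, and $u(\zeta)=0$ otherwise. This function is continuous, subharmonic and $2\pi i$-periodic. Hence
\[
h(x)=\max_{y\in\R}u(x+iy)=\log M_\Omega(e^x)
\]
is convex, and $h(x)/x\to\infty$ by hypothesis. The right derivative $a(x)$ of $h$ is non-decreasing and tends to $\infty$. For large $x$, convexity gives
\begin{equation}\label{convex}
a(x)\leq h(x+1)\quad\text{and}\quad h(x)\leq h(0)+xa(x)\leq2xa(x).
\end{equation}

For each large integer $j$ we partition $[j,j+1)$ into the finitely many non-empty intervals of the form
\[
I=\{x\in[j,j+1):e^k\leq a(x)<e^{k+1}\},\qquad k\in\N .
\]
We write $j(I)=j$ and $k(I)=k$, and denote the length of $I$ by $|I|$. Note that $k(I)\to\infty$ as $j(I)\to\infty$.

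If $M_\Omega$ is assumed to satisfy \eqref{growth}, we fix $p\in(q-1,q)$. Otherwise we put $p=\infty$ and read $j^{-p}$ as $0$.

\begin{defin}
An interval $I$ of the partition is \emph{admissible} if
\[
|I|\geq k(I)^{-2}\quad\text{and}\quad|I|\geq j(I)^{-p}.
\]
We denote by $b(j)$ the total length of the intervals in $[j,j+1)$ that are not admissible.
\end{defin}

The following is a variant of the Borel--Nevanlinna growth lemma.

\begin{la}\label{bad}
There are $\eta,C_*>0$ such that $\sum_{j\geq X}b(j)/j\leq C_*X^{-\eta}$ for large $X$.
\end{la}

\begin{proof}
For each $k$ the set $\{x:e^k\leq a(x)<e^{k+1}\}$ is an interval. So at most two intervals $I$ with $k(I)=k$ have length less than $1$. The intervals with $|I|<k(I)^{-2}$ thus have total length at most $2\sum k^{-2}<4$, and they contribute at most $4/X$ to the sum. This settles the case $p=\infty$.

If $p<\infty$, put $\eta=(p+1-q)/2\in(0,1)$. By \eqref{growth} and \eqref{convex} we have $\log a(x)\leq(x+1)^{q+\eta}$ for large $x$. From one interval to the next, $j(I)$ or $k(I)$ increases. Hence there are $O(X^{q+\eta})$ intervals with $X\leq j(I)<2X$. Those among them with $|I|<j(I)^{-p}$ contribute $O(X^{q+\eta-p-1})=O(X^{-\eta})$. Replacing $X$ by $2^nX$ and summing over $n\geq0$ completes the proof.
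\end{proof}

Let $x_I$ be the midpoint of $I$. We choose $\zeta_I$ with $\re\zeta_I=x_I$, $|\im\zeta_I|\leq\pi$ and $u(\zeta_I)=h(x_I)$.

\begin{la}\label{branches}
There is an absolute constant $C_0>1$ with the following property. Let $I$ be admissible, with $j=j(I)$ sufficiently large, and put $k=k(I)$. Then there is a finite family $\mathcal F_I$ of univalent maps $\varphi:B(j_\varphi,20)\to\C$, where $j_\varphi\in\N$, such that:
\begin{enumerate}
\item[(a)] $\exp\varphi(w)\in\Omega$ and $f(\exp\varphi(w))=e^w$;
\item[(b)] the images of the maps are pairwise disjoint and lie in $B(\zeta_I,|I|/4)$, which is contained in $B(j,5)$;
\item[(c)] $C_0^{-1}e^{-k}\leq|\varphi'|\leq C_0e^{-k}$;
\item[(d)] $\#\mathcal F_I\geq C_0^{-1}e^{2k}|I|^2$;
\item[(e)] $j_\varphi\in h(I)$, and any given integer equals $j_\varphi$ for at most $C_0e^k|I|$ maps $\varphi\in\mathcal F_I$.
\end{enumerate}
\end{la}

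\begin{proof}
Put $\Lambda=e^k|I|/8$. Then $\Lambda\geq e^k/(8k^2)\geq\Lambda_0$ for large $j$. For $|z|<4\Lambda$ let
\[
v(z)=u(\zeta_I+e^{-k}z)-h(x_I).
\]
Since $e^k\leq a<3e^k$ on $I$, we have $v(z)\leq\max\{\re z,3\re z\}$ and
\begin{equation}\label{room}
h(x_I)-4\Lambda\geq h(\inf I)\geq0 .
\end{equation}
So where $v>-4\Lambda$ we have $v=\log|g|$ with the holomorphic function $g(z)=e^{-h(x_I)}f(\exp(\zeta_I+e^{-k}z))$. Thus Lemma~\ref{core} applies.

For each point $z_i$ obtained from it, take a branch $F$ of $\log g$ with $|\im F(z_i)|\leq\pi$. Put
\[
j_\varphi=\lfloor h(x_I)+v(z_i)\rfloor\quad\text{and}\quad
\varphi(w)=\zeta_I+e^{-k}F^{-1}(w-h(x_I)).
\]
As $20+1+\pi<25$, this defines $\varphi$ on $B(j_\varphi,20)$. We have $h(x_I)-\Lambda/2-1<j_\varphi<h(x_I)$, so $j_\varphi\in h(I)$ by \eqref{room}. The other assertions are those of Lemma~\ref{core} after rescaling.
\end{proof}

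Let $\mathcal F(j)$ be the union of the families $\mathcal F_I$ over all admissible $I\subset[j,j+1)$. By (b), the images of the maps in $\mathcal F(j)$ are pairwise disjoint. We give each $\varphi\in\mathcal F_I$ the \emph{weight} $m(\varphi)=|I|/\#\mathcal F_I$, so that
\begin{equation}\label{total}
\sum_{\varphi\in\mathcal F(j)}m(\varphi)=1-b(j).
\end{equation}
For $\varphi\in\mathcal F_I$, $j=j(I)$ and $k=k(I)$, it follows from (d), (e) and \eqref{convex} that
\begin{equation}\label{weight}
m(\varphi)\leq\frac{C_0e^{-2k}}{|I|}\quad\text{and}\quad h(j)\leq j_\varphi\leq12je^k .
\end{equation}

\begin{la}\label{onestep}
Let $I\subset[j,j+1)$ be admissible, let $w$ lie in the image of a map in $\mathcal F_I$, and let $s\geq e^{-k(I)}/(3C_0)$. Then the maps in $\mathcal F(j)$ whose images meet $B(w,s)$ have total weight at most
\[
C_4\,s\min\{1,s/|I|\},
\]
where $C_4$ is an absolute constant.
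\end{la}

\begin{proof}
The images of the maps in $\mathcal F_{I'}$ project into the middle half of $I'$. So if $I'\neq I$ and one of these images meets $B(w,s)$, then $s\geq(|I|+|I'|)/4$.

If $s\geq|I|/4$, then all contributing intervals have length at most $4s$ and meet $(\re w-s,\re w+s)$. Their total length, and hence the total weight, is at most $10s$.

If $s<|I|/4$, then only $I$ contributes. Put $k=k(I)$. By Lemma~\ref{branches}(c), each image has diameter $O(e^{-k})=O(s)$ and area at least $C_0^{-2}e^{-2k}$. The images are disjoint, so $O(s^2e^{2k})$ of them meet $B(w,s)$. By \eqref{weight} their total weight is $O(s^2/|I|)$.
\end{proof}

\section{Proof of Theorem~\ref{thm4}}

A \emph{word} of length $n$ from $j_0$ to $j_n$ is a sequence $(\varphi_0,\dots,\varphi_{n-1})$ with $\varphi_l\in\mathcal F(j_l)$ and $j_{l+1}=j_{\varphi_l}$. Its weight is $\prod_l m(\varphi_l)$. Infinite words are defined in the same way. By \eqref{total}, the weights describe a Markov chain on the large integers that is killed with probability $b(j)$ when it is at $j$.

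\begin{la}\label{survive}
There are arbitrarily large $j_0$ such that the chain started at $j_0$ is never killed with probability at least $1/2$.
\end{la}

\begin{proof}
Let $X$ be a large integer, and start the chain with the uniform distribution on $\{X,\dots,2X-1\}$. Let $P_n(j)$ be the probability that it is at $j$ after $n$ steps. We claim that
\begin{equation}\label{spread}
P_n(j)\leq\frac{2C_5^n}{j},\quad\text{where }C_5=12C_0^2 .
\end{equation}
This is clear for $n=0$. Since $h$ is strictly increasing on $[X,\infty)$, an integer $j'$ lies in $h(I)$ for at most one interval $I\subset[X,\infty)$. By Lemma~\ref{branches}(e), the chain can reach $j'$ only by a map in $\mathcal F_I$. With $j=j(I)$ and $k=k(I)$, we deduce from Lemma~\ref{branches}(e) and \eqref{weight} that, if $P_{n+1}(j')>0$, then
\[
P_{n+1}(j')\leq P_n(j)\cdot C_0e^k|I|\cdot\frac{C_0e^{-2k}}{|I|}
=C_0^2e^{-k}P_n(j)\leq C_5\frac{j}{j'}P_n(j).
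\]
So \eqref{spread} follows by induction.

Choose $L\geq2$ with $L^\eta\geq2C_5$, and take $X$ so large that $h(x)\geq Lx$ for $x\geq X$. Then $P_n(j)=0$ for $j<L^nX$, by \eqref{weight}. By \eqref{spread} and Lemma~\ref{bad}, the probability that the chain is ever killed is
\[
\sum_{n=0}^\infty\sum_jP_n(j)b(j)
\leq\sum_{n=0}^\infty2C_5^nC_*(L^nX)^{-\eta}\leq4C_*X^{-\eta}.
\]
For large $X$ this is at most $1/2$. Hence some $j_0\in\{X,\dots,2X-1\}$ has the required property.
\end{proof}

Fix such a $j_0$, so large that $a(x)\geq1$ and $h(x)\geq2x$ for $x\geq j_0-5$, and that $C_0e^{-k(I)}\leq1/2$ whenever $j(I)\geq j_0$. Let $\Sigma$ be the compact space of infinite words starting at $j_0$. The law of the chain, restricted to the event that it is never killed, is a measure $\nu$ on $\Sigma$ with $\nu(\Sigma)\geq1/2$. The $\nu$-measure of the set of all extensions of a finite word is at most the weight of that word.

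For $\omega=(\varphi_0,\varphi_1,\dots)\in\Sigma$, let $I_n$ be the interval with $\varphi_n\in\mathcal F_{I_n}$. Put $k_n=k(I_n)$ and
\[
\Phi_n=\varphi_0\circ\dots\circ\varphi_{n-1},\qquad
r_n=|\Phi_n'(j_n)|,\qquad m_n=\prod_{l<n}m(\varphi_l),
\]
where $\Phi_0$ is the identity. The map $\Phi_n$ is univalent in $B(j_n,20)$ and satisfies $|\Phi_n'|\leq2^{-n}$ there. The sets $\Phi_n(B(j_n,20))$ belonging to different words of length $n$ are disjoint. Since $\varphi_n$ maps into $B(j_n,5)$, the sets belonging to $\omega$ shrink to a single point $\zeta(\omega)$, which depends continuously on $\omega$. Let $\widetilde E=\zeta(\Sigma)$, let $\mu$ be the image of $\nu$ on $\widetilde E$, and put $E=\exp\widetilde E$.

We first verify the dynamical properties. By Lemma~\ref{branches}(a),
\begin{equation}\label{semi}
f^n(\exp\Phi_n(w))=e^w\quad\text{for }w\in B(j_n,20).
\end{equation}
Let $z=\exp\zeta(\omega)$ and $w_n=\Phi_n^{-1}(\zeta(\omega))$. Then $w_n$ lies in the image of $\varphi_n$. Hence $f^n(z)=e^{w_n}\in\Omega$ and $\log|f^n(z)|\geq j_n-5$. Since $j_{n+1}-5\geq h(j_n)-5\geq h(j_n-5)$, we obtain $\log|f^n(z)|\geq h^n(j_0-5)\to\infty$. Thus $E\subset I(f,\Omega)$, and (a) holds with $r_*=e^{j_0-5}$. The disk $B(j_n,20)$ contains a vertical segment of length $2\pi$ through $w_n$, so (b) follows from \eqref{semi} and $|\Phi_n'|\leq2^{-n}$.

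It remains to estimate the dimensions of $\widetilde E$, which equal those of $E$.

\begin{la}\label{sizes}
For each $\delta\in(0,1)$ there is $C_\delta$ such that, for all $\omega\in\Sigma$ and $n\geq0$,
\[
m_n\leq C_\delta r_n^{2-\delta}\quad\text{and}\quad j_n\leq C_\delta r_n^{-1-\delta}.
\]
\end{la}

\begin{proof}
Put $S_n=k_0+\dots+k_{n-1}$. Lemma~\ref{branches}(c), the estimates \eqref{weight} and the inequality $|I_l|\geq k_l^{-2}$ give
\[
|\log r_n+S_n|\leq n\log C_0,\qquad
m_n\leq e^{-2S_n}\prod_{l<n}C_0k_l^2,\qquad
j_n\leq j_0\,12^ne^{S_n}.
\]
Since $j_l\geq2^lj_0$, we have $k_l\to\infty$ uniformly in $\omega$. Hence $n+\sum_{l<n}\log k_l=o(S_n)$ as $n\to\infty$, uniformly in $\omega$. There are only finitely many words of each length, so the lemma follows.
\end{proof}

Let $\zeta=\zeta(\omega)$. By Lemma~\ref{koebe}, the disk $B(\zeta,r_n/12)$ lies in $\Phi_n(B(j_n,20))$. Any word whose point lies in this disk therefore has the same first $n$ letters as $\omega$. Thus
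\[
\mu(B(\zeta,r_n/12))\leq m_n\leq C_\delta r_n^{2-\delta}.
\]
As $r_n\to0$ and $\delta$ is arbitrary, Lemma~\ref{mass} gives $\dimP\widetilde E=2$.

Suppose now that \eqref{growth} holds, so that $p<\infty$. Given $0<r\leq1/12$, choose $n$ with $r_{n+1}<12r\leq r_n$, and put $s=12r/r_n$. By Lemmas~\ref{koebe} and~\ref{branches}(c),
\[
B(\zeta,r)\subset\Phi_n(B(w_n,s))\quad\text{and}\quad
s\geq\frac{r_{n+1}}{r_n}\geq\frac{e^{-k_n}}{3C_0}.
\]
A word whose point lies in $B(\zeta,r)$ has the same first $n$ letters as $\omega$, and the image of its next letter meets $B(w_n,s)$. So Lemma~\ref{onestep} gives
\[
\mu(B(\zeta,r))\leq C_4\,m_n\,s\min\{1,s/|I_n|\}.
\]
Put $\theta=1/(p+1)$, so that $p\theta=1-\theta$. Since $|I_n|\geq j_n^{-p}$, the minimum is at most $(s/|I_n|)^\theta\leq s^\theta j_n^{1-\theta}$. By Lemma~\ref{sizes} there is a constant $C$, independent of $\omega$ and $r$, such that
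\[
\mu(B(\zeta,r))\leq C\,r_n^{2-\delta}\Bigl(\frac r{r_n}\Bigr)^{1+\theta}r_n^{-(1+\delta)(1-\theta)}
=C\,r^{1+\theta}r_n^{-\delta(2-\theta)}\leq C\,r^{1+\theta-2\delta}.
\]
In the last step we used $r\leq r_n\leq1$. Applying Lemma~\ref{mass} and letting $\delta\to0$, we obtain
\[
\dimH\widetilde E\geq1+\frac1{p+1}.
\]
The right side exceeds $d$ if $p$ is close enough to $q-1$. This proves Theorem~\ref{thm4}.

\section{Proof of Theorem~\ref{thm3}}

We construct a function with a tract that is alternately wide and thin. The wide parts keep the lower order finite. The thin parts are so long that no escaping orbit can jump over them. The use of thin tracts to obtain small dimension goes back to \cite{Sta91,ReS}.

Let $H=\{x+iy:x>-14\log^+|y|\}$. We need the following form of an approximation theorem of Rempe-Gillen \cite[Theorem~1.7]{Rem}.

\begin{la}\label{approx}
Let $\Psi$ map an unbounded simply connected domain $T\subset\C$ conformally onto $H$, and suppose that $\Psi^{-1}(w)\to\infty$ as $w\to\infty$ in $H$. Then there is $f_0\in\mathcal B$ such that $f_0-\exp\Psi$ is bounded in $T$ and $f_0$ is bounded outside $T$.
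\end{la}

Put $t_1=100$ and
\[
\alpha_n=4t_n,\qquad\beta_n=\exp(\exp(\alpha_n+1)),\qquad t_{n+1}=\exp(3\beta_n).
\]
In the half-strip $Q=\{\xi:\re\xi>100,\ |\im\xi|<\pi\}$ define
\[
\psi(\xi)=\log\xi+\frac12\sum_{n=1}^\infty\frac{t_n\xi^2}{(\xi+t_n)^2},
\quad\text{so that}\quad
\psi'(\xi)=\frac1\xi+\sum_{n=1}^\infty\frac{t_n^2\xi}{(\xi+t_n)^3}.
\]
Every term of $\psi'$ has argument at most $4\pi/100$ in modulus. Hence $\re\psi'>0$, so $\psi$ is univalent in $Q$ and increasing on the real axis. Writing $\sigma=\re\xi$, we have
\begin{equation}\label{terms}
\left|\frac{t_n^2\xi}{(\xi+t_n)^3}\right|\leq1.01\min\left\{\frac4{27},\frac\sigma{t_n},\frac{t_n^2}{\sigma^2}\right\}.
\end{equation}
At most one $t_n$ lies in $[\sigma/10,100\sigma]$, and it follows that
\begin{equation}\label{psi}
|\psi'(\xi)|\leq\tfrac14\quad\text{and}\quad|\psi(\xi)-\psi(\sigma)|<1 .
\end{equation}
In particular $|\im\psi|<1$. Note also that $\psi(\sigma)\geq\log\sigma$.

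\begin{la}\label{thin}
If $\xi\in Q$ and $x=\re\psi(\xi)\in[\alpha_n,\beta_n]$, then $|\im\psi(\xi)|\leq20e^{-x/2}$.
\end{la}

\begin{proof}
We have $\log\sigma\leq\beta_n+1$, so $\sigma^2\leq t_{n+1}$. Hence
\[
x-1\leq\psi(\sigma)\leq\log\sigma+\frac12\sum_{l\leq n}t_l+\frac12\sum_{l>n}\frac{\sigma^2}{t_l}\leq\log\sigma+t_n+1 .
\]
As $x\geq4t_n$, this gives $\sigma\geq e^{x/2}\geq t_n^2$. By \eqref{terms} we now have $|\psi'|\leq6/\sigma$ on the segment from $\sigma$ to $\xi$, and the lemma follows.
\end{proof}

Choose $w_0>1$ so large that $w\mapsto\log(w+w_0)$ maps $H$ into $Q$. Then $w\mapsto\exp\psi(\log(w+w_0))$ is univalent in $H$ and tends to $\infty$ with $w$. Let $T$ be its image and $\Psi$ its inverse, and let $f_0$ be given by Lemma~\ref{approx}.

Define $R_n$ by $\log R_n=\psi(t_n)-1$, so that $\log R_n\geq t_n/8$. Let $n\geq2$ and $z=\exp\psi(\xi)\in T$, with $|z|=R_n$. Then $\sigma<t_n$ by \eqref{psi}, and so $\re\Psi(z)\leq e^{t_n}$. Hence $\log\log M(R_n,f_0)\leq t_n+1$ for large $n$, and $f_0$ has lower order at most $8$.

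For large $\re w$ we have $f_0(\Psi^{-1}(w))=\exp G(w)$, where $G(w)=w+O(e^{-\re w})$ and hence $G'(w)\to1$ as $\re w\to\infty$. So for some $X_0>2$ the function $G$ has an inverse in $\{\re w>X_0\}$ with $|G^{-1}(w)-w|\leq1$ and $|(G^{-1})'|\leq2$. Put
\[
\varphi(w)=\psi\bigl(\log(G^{-1}(w)+w_0)\bigr).
\]
If $X_0$ is large enough, then every $z$ with $|f_0(z)|>e^{X_0}$ has the form $z=\exp\varphi(w)$ with $e^w=f_0(z)$. By \eqref{psi} and the definition of $\beta_n$,
\begin{equation}\label{phi}
|\varphi'(w)|\leq\frac1{|w|},\qquad\text{and}\qquad
\re w\leq\beta_n\ \text{ whenever }\re\varphi(w)<\alpha_n .
\end{equation}

Let $f=e^{-\tau}f_0$ with $\tau\geq0$. Then $f\in\mathcal B$, and $f$ has the same lower order as $f_0$. Given $s>1$, choose $X>X_0$, independently of $\tau$, such that
\[
\sum_{k\in\Z}\max\{X,|k|\}^{-s}\leq\tfrac12 .
\]
We show that the set $Y=\{z:|f^n(z)|\geq e^X\text{ for all }n\geq0\}$ satisfies $\dimH Y\leq s$.

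Put $P=\{\zeta:\re\zeta\geq X,\ |\im\zeta|\leq1\}$ and $\varphi_k(\zeta)=\varphi(\zeta+\tau+2\pi ik)$. By \eqref{phi}, the map $\varphi_k$ is Lipschitz on $P$ with constant $1/\max\{X,|k|\}$. For $z\in Y$ there are unique points $\zeta_n\in P$ with $f^n(z)=e^{\zeta_n}$, and each $\zeta_n$ equals $\varphi_k(\zeta_{n+1})$ for some $k$. Denote the $s$-dimensional Hausdorff content by $\mathcal H^s_\infty$. For $V\subset P$, the set of points $\zeta_0$ with $\zeta_n\in V$ thus has content at most $2^{-n}\mathcal H^s_\infty(V)$. So if $\mathcal H^s_\infty(V)<\infty$, then the set of points $\zeta_0$ with $\zeta_n\in V$ for infinitely many $n$ has content zero.

We apply this to the sets
\[
V_N=\{x+iy\in P:x\leq N\text{ or }|y|\leq20e^{-x/2}\},\qquad N\in\N .
\]
For $j\geq N$, the part of $V_N$ with $j<x\leq j+1$ is covered by $O(e^{j/2})$ disks of radius $e^{-j/2}$. As $s>1$, it follows that $\mathcal H^s_\infty(V_N)<\infty$.

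Moreover, every sequence $(\zeta_n)$ as above visits some $V_N$ infinitely often. This is clear unless $\re\zeta_n\to\infty$. In that case take a large $l$ and the first $n$ with $\re\zeta_n\geq\alpha_l$. Then $\re\zeta_n\leq\beta_l$ by \eqref{phi}, so $\zeta_n\in V_1$ by Lemma~\ref{thin}. Since $n\to\infty$ as $l\to\infty$, there are infinitely many such visits. We conclude that $\dimH Y\leq s$.

Now $I(f)\subset\bigcup_nf^{-n}(Y)$, and taking preimages under $f$ does not increase the dimension. As $s>1$ was arbitrary, $\dimH I(f)\leq1$ for every $\tau\geq0$. Equality holds because $A(f)$ contains unbounded connected sets \cite{RS12}. Finally, take $s=1+\eps$ and choose $\tau$ so large that $f$ maps $B(0,e^X)$ into itself. This disk then lies in $F(f)$, so $J(f)\subset Y$ and $\dimH J(f)\leq1+\eps$. This proves Theorem~\ref{thm3}.

\section{Concluding remarks}

1. The estimates in Theorems~\ref{thm1} and~\ref{thm2} remain true after intersecting with any open set $U$ that meets $J(f)$. Indeed, for large $j_0$ the compact set $E$ does not contain the exceptional value of $f$, if there is one, and so $E\subset f^n(U)$ for large $n$. Both $A(f)$ and $J(f)$ are completely invariant, and $f^n$ is locally Lipschitz.

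2. Theorem~\ref{thm4} applies to every meromorphic function with a direct tract $D$. It gives $\dimP I(f,D)=2$, and $\dimH I(f,D)\geq1+1/q$ if $M_D$ satisfies \eqref{growth}. By (b), the same holds for $I(f,D)\cap J(f)$ if $F(f)$ has no multiply connected component. The possibility of extending the result on packing dimension to meromorphic functions was raised in \cite{Ber}.

3. We have made no attempt to minimise the lower order in Theorem~\ref{thm3}. The construction gives at most $8$, whereas the least possible lower order in $\mathcal B$ is $1/2$.

\end{document}
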